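\documentclass[a4paper,oneside,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\imat}{\sqrt{-1}\,}

\title[Weierstrass divisors and irregular varieties]{Weierstrass divisors in higher dimension and a quadratic Castelnuovo--de Franchis inequality}
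\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Weierstrass divisors of the powers of an ample line bundle on a projective manifold. On a curve, Mumford and Neeman showed that their limit distribution is the Bergman measure. In any dimension we prove that their limit cohomology class dominates the class of the Bergman form. We apply this to varieties of general type with irregularity $q\geqslant2$. A minimal surface without pencils of genus at least two satisfies $K^2\geqslant\frac{56}{25}(q-2)^2$. Such a surface can attain the Castelnuovo--de Franchis bound $p_g=2q-3$ only for $q=3,4$, which settles a question of Mendes Lopes and Pardini. An $n$-fold without irregular fibrations satisfies $q\leqslant n\vol^{1/n}+n^2$. The exponents in both estimates are optimal.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and related results}

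The subject of this paper is the asymptotic behaviour of the Wronskians of high powers $L^N$ of an ample line bundle, and the restrictions that it places on the number of holomorphic $1$-forms. On a curve of positive genus the zeros of these Wronskians are the higher Weierstrass points. Mumford \cite{Mu75} compared them to the torsion points of an elliptic curve, and by the theorem of Mumford and Neeman \cite{Ne} they are equidistributed for the Bergman measure. Weierstrass loci in higher dimension were introduced by Ogawa \cite{Og} and Iitaka \cite{Ii}.

Bounding the irregularity $q=h^0(X,\Omega_X)$ is a classical problem. Let $X$ be a minimal surface of general type with no pencil of genus $\geqslant2$, that is, no morphism onto a curve of genus $\geqslant2$. The Castelnuovo--de Franchis inequality states that
\begin{equation}\label{cdf}
p_g\geqslant 2q-3 .
\end{equation}
Equality holds for the symmetric square of a general curve of genus $3$, and for the surfaces of Schoen \cite{Sc,CMR}, which have $q=4$. Mendes Lopes and Pardini \cite{MP10,MP12} raised the question of the existence of such extremal surfaces with larger irregularity. With Pirola they excluded $q=5$ \cite{MPP}, leaving open the range $q\geqslant6$.

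Inequality \eqref{cdf} has been extended in several directions. For an irregular $n$-fold without irregular fibrations, Pareschi and Popa \cite{PP} proved that $\chi(K_X)\geqslant q-n$. Causin--Pirola \cite{CP} and Lazarsfeld--Popa \cite{LP} bounded other Hodge numbers. The Severi inequality $\vol(X)\geqslant2\,n!\,\chi(K_X)$ of Pardini \cite{Pa}, Barja \cite{Bar} and Zhang \cite{Zh} then bounds the canonical volume from below. The volume bounds obtained in this way are linear in $q$, whereas the volume of the $n$-th symmetric power of a curve grows like $q^n$. We show that $q^n$ is the true order.

We work over $\mathbb C$. A point is \emph{very general} if it lies outside a suitable countable union of proper subvarieties. Let $X$ be a projective manifold of dimension $n$ and $L$ an ample line bundle. Put $d_N=h^0(X,L^N)$. Let $\pi:Y\to X$ be the bundle of complete flags $0=F_0\subset F_1\subset\dots\subset F_n=T_x^*X$, with tautological line bundles $Q_i=F_i/F_{i-1}$. The Wronskian of $H^0(X,L^N)$ defines an effective divisor $W_N$ on $Y$, the \emph{Weierstrass divisor} (see Section \ref{s:back}). For $n=1$ we have $Y=X$ and $W_N$ is the usual divisor of Weierstrass points.

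\begin{definition}
Let $\eta_1,\dots,\eta_q$ be a basis of $H^0(X,\Omega_X)$ such that
\begin{equation}\label{norm}
\int_X\imat\eta_j\wedge\overline\eta_k\wedge c_1(L)^{n-1}=\frac{(L^n)}{n}\,\delta_{jk}.
\end{equation}
The \emph{Bergman form} of $(X,L)$ is $\beta_L=\sum_j\imat\eta_j\wedge\overline\eta_j$.
\end{definition}

Our first result is a cohomological version of the theorem of Mumford and Neeman. Braces denote classes in real cohomology.

\begin{theorem}\label{t:class}
Let $L$ be an ample line bundle on a projective manifold $X$. The classes $\{W_N\}/(Nd_N)$ converge to a class $w(L)$, and
\[
w(L)-\pi^*\{\beta_L\}
\]
is a limit of classes of effective $\Q$-divisors on $Y$.
\end{theorem}

\begin{remark}
On a curve of genus $g$ both $w(L)$ and $\beta_L$ have degree $g\deg L$, so the theorem is sharp. The statement concerns cohomology classes only. We do not prove that the currents $[W_N]/(Nd_N)$ converge for $n\geqslant2$, and the applications do not require it.
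\end{remark}

Now let $L$ be a nef and big $\Q$-divisor. Let $\sigma$ be the blow-up of a very general point, with exceptional divisor $E$. Set
\[
S(L)=\frac1{(L^n)}\int_0^\infty\vol(\sigma^*L-tE)\,dt,\qquad
\mu(L)=\sup_{0\neq\mathcal F\subset\Omega_X}\frac{c_1(\mathcal F)\cdot L^{n-1}}{\rk\mathcal F}.
\]
The first number is the asymptotic mean order of vanishing of sections at the point, cf.\ \cite{MR}. If $X$ is of general type, we write $S(K_X)$ for $S(L)$, where $L$ is the canonical divisor of the canonical model \cite{BCHM}, pulled back to a resolution. The numerical form of Theorem \ref{t:class} is the following.

\begin{theorem}\label{t:slope}
Let $L$ be a nef and big $\Q$-divisor on a projective manifold $X$ of dimension $n$ and irregularity $q$. Then
\begin{equation}\label{slope}
S(L)\,\mu(L)\geqslant\frac{q-n}{n}\,(L^n).
\end{equation}
If $X$ is of general type, then
\begin{equation}\label{SK}
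S(K_X)\geqslant q-n .
\end{equation}
\end{theorem}

Equality holds in \eqref{SK} for products of curves of genus $\geqslant2$. Theorem \ref{t:slope} has the following consequence for surfaces.

\begin{theorem}\label{t:surf}
Let $X$ be a minimal surface of general type with $q\geqslant2$ and with no pencil of genus $\geqslant2$. Then
\[
K_X^2\geqslant\frac{56}{25}(q-2)^2,\qquad p_g\geqslant q-1+\frac{56}{225}(q-2)^2 .
\]
\end{theorem}

\begin{corollary}\label{c:cdf}
A minimal surface of general type with $p_g=2q-3$ and with no pencil of genus $\geqslant2$ exists if and only if $q\in\{3,4\}$.
\end{corollary}

An \emph{irregular fibration} of an $n$-fold $X$ is a surjective morphism with connected fibres onto a normal variety $Z$, with $0<\dim Z<n$, whose smooth models have maximal Albanese dimension.

\begin{theorem}\label{t:high}
Let $X$ be a projective manifold of general type, of dimension $n$ and irregularity $q$, without irregular fibrations. Then
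\[
q\leqslant n\vol(X)^{1/n}+n^2 .
\]
\end{theorem}

The exponents in Theorems \ref{t:surf} and \ref{t:high} cannot be improved, and some hypothesis on fibrations is necessary (Example \ref{e:sym}). We know of no earlier superlinear bound under these hypotheses. This comparison rests on the works cited above; we have not checked the applications against the most recent preprints.

The main step is to let the line bundle vary with the point. We compute at $x$ the Wronskian of $L^N\otimes P_x$, where $P_x\in\Pic^0(X)$ is a multiple of the Albanese image of $x$. The Poincar\'e bundle lowers the degree of this Wronskian by a term linear in the multiple. The determinant of the space of sections raises it by a quadratic term. For the best multiple the net gain is the Bergman class.

The paper is arranged in five sections. Section \ref{s:back} constructs the Wronskians and computes their limit class. Theorems \ref{t:class} and \ref{t:slope} are proved in Section \ref{s:main}. The applications follow: irregular surfaces in Section \ref{s:surf}, and varieties of any dimension, including ball quotients, in Section \ref{s:high}.

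\section{Background on Wronskians and Okounkov bodies}\label{s:back}

We order $\N^n$ first by $|\alpha|=\sum\alpha_i$ and then lexicographically. Let $y\in Y$ be a flag at $x$. Coordinates $z_1,\dots,z_n$ centred at $x$ are \emph{adapted} to $y$ if $dz_1,\dots,dz_i$ span $F_i$ for each $i$. Expand a non-zero section of a line bundle $M$ as $s=\sum c_\alpha(s)z^\alpha e$, where $e$ is a local frame. Let $v_y(s)$ be the least $\alpha$ with $c_\alpha(s)\ne0$.

A change of adapted coordinates replaces $z_i$ by a non-zero multiple of $z_i$ plus larger monomials. Hence $\alpha=v_y(s)$ and the leading term
\[
c_\alpha(s)\,e\otimes dz_1^{\alpha_1}\cdots dz_n^{\alpha_n}\in M_x\otimes Q^\alpha_y,\qquad Q^\alpha:=Q_1^{\alpha_1}\otimes\dots\otimes Q_n^{\alpha_n},
\]
do not depend on any choice. The set $\Gamma_y(M)$ of values of $v_y$ on $H^0(X,M)\setminus\{0\}$ has exactly $h^0(X,M)$ elements.

\begin{lemma}\label{l:wr}
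Let $Z$ be a connected projective manifold and $\mathcal M$ a line bundle on $X\times Z$ such that $h^0(X,\mathcal M_z)=d>0$ for all $z$. Let $\mathcal E$ be the vector bundle on $Z$ with fibres $H^0(X,\mathcal M_z)$. Then $\Gamma_y(\mathcal M_z)$ equals a fixed set $\Gamma$ for $(y,z)$ in a dense Zariski open subset of $Y\times Z$. If $\gamma=\sum_{\alpha\in\Gamma}\alpha$, the line bundle
\[
(\det\mathcal E)^{-1}\otimes\mathcal M^{d}\otimes Q^\gamma
\]
on $Y\times Z$ has a canonical non-zero section, called the Wronskian.
\end{lemma}

\begin{proof}
Locally on $Y\times Z$ choose a frame $s_1,\dots,s_d$ of $\mathcal E$, a frame of $\mathcal M$, and adapted coordinates that depend holomorphically on $y$. The number of elements $\leqslant\alpha$ in $\Gamma_y(\mathcal M_z)$ is the rank of the holomorphic matrix $(c_{\alpha'}(s_j))_{\alpha'\leqslant\alpha,\,j}$. Orders of vanishing are bounded in terms of the degree of $\mathcal M_z$, so only finitely many $\alpha$ matter. All these ranks are maximal outside a proper analytic subset. This gives $\Gamma$.

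Consider the local holomorphic function $\det(c_\alpha(s_j))_{\alpha\in\Gamma,\,j}$. At a point where $\Gamma_y(\mathcal M_z)=\Gamma$, choose a basis $(t_\alpha)_{\alpha\in\Gamma}$ with $v_y(t_\alpha)=\alpha$. In this basis the matrix is triangular. So the determinant represents the map that sends $\bigwedge t_\alpha$ to the product of the leading terms of the $t_\alpha$. This map is non-zero and independent of coordinates and frames. The local sections thus agree on a dense set, and they glue.
\end{proof}

When $Z$ is a point and $\mathcal M=L^N$, we write $\gamma_N$ for $\gamma$, and $W_N$ is the divisor of the Wronskian. Thus
\begin{equation}\label{WN}
\{W_N\}=Nd_N\,\pi^*c_1(L)+c_1(Q^{\gamma_N}).
\end{equation}

After the substitution $\alpha\mapsto(|\alpha|,\alpha_1,\dots,\alpha_{n-1})$, the valuation $v_y$ becomes the valuation of a linear flag in the exceptional divisor of the blow-up of $x$. So the results of Lazarsfeld and Musta\c t\u a apply to it.

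\begin{theorem}[{\cite[Th.\,A, Prop.\,4.1]{LM}}]\label{t:LM}
Let $M$ be ample. The closed convex hull $\Delta_y(M)$ of $\bigcup_N\frac1N\Gamma_y(M^N)$ is a convex body of volume $(M^n)/n!$. It depends only on $y$ and on the numerical class of $M$.
\end{theorem}

Since $h^0(X,M^N)\sim N^n(M^n)/n!$, the set $\Gamma_y(M^N)$ contains all but $o(N^n)$ of the lattice points of $N\Delta_y(M)$. Hence the barycentre of $\frac1N\Gamma_y(M^N)$ tends to that of $\Delta_y(M)$.

Let $\widehat A=\Pic^0(X)$ and let $\cP$ be the normalized Poincar\'e bundle on $X\times\widehat A$. For large $N$, Kodaira's vanishing theorem shows that Lemma \ref{l:wr} applies to $\mathcal M=L^N\otimes\cP$, with $d=d_N$. We write $\mathcal E_N$ and $\gamma'_N$ for the resulting $\mathcal E$ and $\gamma$.

\begin{corollary}\label{c:bary}
The sequences $\gamma_N/(Nd_N)$ and $\gamma'_N/(Nd_N)$ have the same limit $b\in\R^n$, and $b_1+\dots+b_n=S(L)$.
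\end{corollary}

\begin{proof}
Multiplication by $N$ is surjective on $\widehat A$. So for a very general pair $(y,P)$, the sets $\Gamma_y(L^N)$ and $\Gamma_y((L\otimes P)^N)$ are the generic sets of the two families for all large $N$. Both sequences therefore tend to the barycentre of $\Delta_y(L)=\Delta_y(L\otimes P)$. Moreover
\[
|\gamma_N|=\sum_{k\geqslant1}h^0(N\sigma^*L-kE).
\]
We divide by $Nd_N$ and obtain the last assertion by dominated convergence.
\end{proof}

\section{The limit class and the Bergman form}\label{s:main}

Theorems \ref{t:class} and \ref{t:slope} both follow from the next statement.

\begin{proposition}\label{p:key}
Let $L$ be ample. For all large $N$ divisible by a fixed integer $m$, there is a line bundle $M_N$ on $X$ such that $\pi^*M_N\otimes Q^{\gamma'_N}$ has a non-zero section and
\begin{equation}\label{MN}
\frac{c_1(M_N)}{Nd_N}\longrightarrow c_1(L)-\{\beta_L\}.
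\end{equation}
\end{proposition}

We need two lemmas. Let $a:X\to A$ be the Albanese map. We regard the $\eta_j$ also as forms on $A$. Then $\cP=(a\times1)^*\cP_A$, where $\cP_A$ is the Poincar\'e bundle on $A\times\widehat A$. The class $c_1(\cP)$ is real of type $(1,1)$, lies in $H^1(X)\otimes H^1(\widehat A)$, and is non-degenerate as a tensor. Hence there is a basis $\xi_1,\dots,\xi_q$ of the holomorphic $1$-forms on $\widehat A$ such that $c_1(\cP)$ is represented by
\begin{equation}\label{poinc}
\wp=\sum_j\imat\big(\eta_j\wedge\overline\xi_j+\xi_j\wedge\overline\eta_j\big).
\end{equation}
Put $\theta=\sum_j\imat\xi_j\wedge\overline\xi_j$. This is a K\"ahler form on $\widehat A$.

\begin{lemma}\label{l:grr}
The class $\{\theta\}$ is rational, and
\[
\frac{c_1(\mathcal E_N)}{d_N}=-\frac{\{\theta\}}N+{\rm O}(N^{-2})\quad\text{in }H^2(\widehat A,\R).
\]
\end{lemma}

\begin{proof}
Let $p:X\times\widehat A\to\widehat A$ be the projection. The part of $\wp^2$ that has type $(1,1)$ along $X$ is
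\[
-2\sum_{j,k}\big(\imat\eta_j\wedge\overline\eta_k\big)\wedge\big(\imat\xi_k\wedge\overline\xi_j\big).
\]
By \eqref{norm},
\[
p_*\big(c_1(\cP)^2c_1(L)^{n-1}\big)=-\frac{2(L^n)}n\{\theta\}.
\]
In particular $\{\theta\}$ is rational. The higher direct images of $L^N\otimes\cP$ vanish, so the Grothendieck--Riemann--Roch theorem gives
\[
c_1(\mathcal E_N)=\frac{N^{n-1}}{2(n-1)!}\,p_*\big(c_1(\cP)^2c_1(L)^{n-1}\big)+{\rm O}(N^{n-2}).
\]
It remains to divide by $d_N=N^n(L^n)/n!+{\rm O}(N^{n-1})$.
\end{proof}

\begin{lemma}\label{l:psi}
There are a morphism $\psi:X\to\widehat A$ and an integer $m\geqslant1$ such that $\psi^*\xi_j=m\eta_j$ for all $j$.
\end{lemma}

\begin{proof}
Choose an ample line bundle $\Theta$ on $\widehat A$ with class $k\{\theta\}$, where $k\geqslant1$ is an integer. It defines an isogeny $\phi:\widehat A\to A$ such that
\[
(\phi\times1)^*\cP_A\simeq(p_1+p_2)^*\Theta\otimes p_1^*\Theta^{-1}\otimes p_2^*\Theta^{-1}
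\]
on $\widehat A\times\widehat A$, see \cite[\S8]{Mu70}. Comparing Chern classes with \eqref{poinc}, we get $\phi^*\eta_j=k\xi_j$. There is an isogeny $\phi':A\to\widehat A$ such that $\phi\circ\phi'$ is multiplication by some $m\geqslant1$. Take $\psi=k\,\phi'\circ a$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:key}]
Let $m$ divide $N$. For $P\in\widehat A$ define
\[
f_P:X\to\widehat A,\qquad f_P(x)=P-\frac Nm\,\psi(x).
\]
As $P$ varies, the graphs of the maps $f_P\circ\pi$ cover $Y\times\widehat A$. So we can fix $P$ such that the Wronskian of $L^N\otimes\cP$ does not vanish identically on this graph. Its restriction is a non-zero section of $\pi^*M_N\otimes Q^{\gamma_N'}$, where
\[
M_N=f_P^*(\det\mathcal E_N)^{-1}\otimes\big(L^N\otimes(1,f_P)^*\cP\big)^{d_N}.
\]
Since $f_P^*\xi_j=-N\eta_j$, we have
\[
f_P^*\theta=N^2\beta_L,\qquad(1,f_P)^*\wp=-2N\beta_L,
\]
and $f_P^*$ has norm ${\rm O}(N^2)$ on $H^2(\widehat A,\R)$. Lemma \ref{l:grr} now yields
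\[
\frac{c_1(M_N)}{Nd_N}=\{\beta_L\}+c_1(L)-2\{\beta_L\}+{\rm O}(N^{-1}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:class}]
By \eqref{WN} and Corollary \ref{c:bary}, the limit exists and equals
\[
w(L)=\pi^*c_1(L)+\sum_ib_i\,c_1(Q_i).
\]
Divide the divisors of the sections in Proposition \ref{p:key} by $Nd_N$. By \eqref{MN} and Corollary \ref{c:bary}, their classes tend to $w(L)-\pi^*\{\beta_L\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:slope}]
Suppose first that $L$ is ample. Both sides of \eqref{slope} are homogeneous of degree $n$, so we may take $L$ to be a line bundle. By the Borel--Weil theorem, for $\gamma\in\N^n$ the bundle $\pi_*Q^\gamma$ is either zero or a Schur power of $\Omega_X$, which is a direct summand of $\Omega_X^{\otimes|\gamma|}$. Proposition \ref{p:key} therefore gives a non-zero map
\[
M_N^{-1}\longrightarrow\Omega_X^{\otimes|\gamma'_N|}.
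\]
Tensor products of slope semistable sheaves are semistable modulo torsion \cite[Th.\,3.1.4]{HL}. So the maximal slope of the target is $|\gamma'_N|\,\mu(L)$, and
\[
-c_1(M_N)\cdot L^{n-1}\leqslant|\gamma_N'|\,\mu(L).
\]
We divide by $Nd_N$ and let $N\to\infty$. By \eqref{norm}, $\{\beta_L\}\cdot L^{n-1}=q(L^n)/n$. This gives \eqref{slope}.

Now let $L$ be nef and big. Choose an ample $H$ such that $\Omega_X$ embeds in a direct sum of copies of $H$. Then $(\rk\mathcal F)H-c_1(\mathcal F)$ is effective for every $\mathcal F\subset\Omega_X$. Expanding $(L+\delta H)^{n-1}$, we find
\[
\mu(L+\delta H)\leqslant\mu(L)+{\rm O}(\delta).
\]
Also $S(L+\delta H)\to S(L)$, by continuity of the volume. So \eqref{slope} follows from the ample case as the rational number $\delta>0$ tends to $0$.

Finally, let $X$ be of general type, with canonical model $X_c$. We may assume that $\rho:X\to X_c$ is a morphism, and we put $L=\rho^*K_{X_c}$. The tangent sheaf of $X_c$ is slope semistable with respect to $K_{X_c}$, by Enoki \cite{En} and Guenancia \cite[Th.\,A]{Gu}. Exceptional divisors of $\rho$ have degree zero against $L^{n-1}$. Hence $\mu(L)=(L^n)/n$, and \eqref{slope} becomes \eqref{SK}.
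\end{proof}

\section{Geography of irregular surfaces}\label{s:surf}

For a nef $\Q$-divisor $L$, let
\[
\varepsilon(L)=\inf_{C\ni x}\frac{L\cdot C}{\mult_xC}=\max\{t:\sigma^*L-tE\text{ is nef}\}
\]
be the Seshadri constant at a very general point $x$. Here $C$ runs over irreducible curves. We have $\varepsilon(L)^n\leqslant(L^n)$. We shall use the principle, due to Nakamaye and Hwang--Keum (see \cite{HK}), that a small Seshadri constant comes from a fibration. It rests on an estimate of Ein and Lazarsfeld \cite{EL}, which was sharpened as follows.

\begin{theorem}[{Knutsen--Syzdek--Szemberg \cite{KSS}, Bastianelli \cite{Bas}}]\label{t:KSS}
Let $C$ be an irreducible curve on a smooth projective surface, with multiplicity $m\geqslant2$ at a very general point of the surface. Then $C^2\geqslant m(m-1)+\operatorname{gon}(\widetilde C)$, where $\widetilde C$ is the normalization.
\end{theorem}

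\begin{lemma}\label{l:S}
Let $L$ be nef and big on a smooth projective surface, and put $V=L^2$. If $0<e\leqslant\varepsilon(L)$ and $e^2<V$, then $S(L)\leqslant\frac13(e+V/e)$.
\end{lemma}

\begin{proof}
Put $D_t=\sigma^*L-tE$. For $t\leqslant e$ this class is nef, with volume $V-t^2$. Let $t>e$ be such that $D_t$ is big, and let $P_t$ be the positive part of its Zariski decomposition. Since $D_e$ is nef, the Hodge index theorem gives
\[
\sqrt{\vol(D_t)\,(V-e^2)}\leqslant P_t\cdot D_e\leqslant D_t\cdot D_e=V-et .
\]
Therefore
\[
V\,S(L)\leqslant\int_0^e(V-t^2)\,dt+\int_e^{V/e}\frac{(V-et)^2}{V-e^2}\,dt=\frac{V(e^2+V)}{3e}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:surf}]
Put $V=K_X^2$ and $e=\sqrt{7V/8}$. If $\varepsilon(K_X)\geqslant e$, then \eqref{SK} and Lemma \ref{l:S} give
\[
q-2\leqslant\frac13\Big(e+\frac Ve\Big)=5\sqrt{\frac V{56}},
\]
which is the first inequality.

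Otherwise there is an irreducible curve $C$ with multiplicity $m\geqslant1$ at a very general point $x$ and with $K_X\cdot C<em$. The Hodge index theorem gives $C^2<\frac78m^2$. The curve $C$ is not rational, because $X$ is of general type. If $m\geqslant2$, Theorem \ref{t:KSS} gives
\[
C^2\geqslant m^2-m+2=\tfrac78m^2+\tfrac18(m-4)^2,
\]
a contradiction. Thus $m=1$ and $C^2\leqslant0$. By adjunction, $2p_a(C)-2\leqslant K_X\cdot C<e$.

Let $B\subset A$ be the image of the Jacobian of $\widetilde C$. The map $X\to A/B$ contracts $C$. There are only countably many abelian subvarieties of $A$ and $x$ is very general, so this map is not generically finite. Its image generates $A/B$. Hence either $B=A$, or its Stein factorization is a pencil of genus at least $\dim A/B$. In both cases $\dim A/B\leqslant1$, so $p_a(C)\geqslant\dim B\geqslant q-1$. It follows that $2(q-2)<e<\sqrt V$, which is stronger than the first inequality.

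The second inequality follows from the first and from the Bogomolov--Miyaoka--Yau inequality $K_X^2\leqslant9(p_g-q+1)$, see \cite[Ch.\,VII]{BHPV}.
\end{proof}

One numerical case needs a separate argument. The vector bundle in the next proof is of the kind used in \cite{LP} to bound $h^{1,1}$. It is an orthogonal instanton bundle in the sense of \cite{FFM}, where such bundles are shown not to exist. In our case a characteristic class is enough.

\begin{lemma}\label{l:six}
A smooth projective surface with $q=6$ and with no pencil of genus $\geqslant2$ has $h^{1,1}\neq16$.
\end{lemma}

\begin{proof}
Let $\eta,\eta'$ be non-zero holomorphic $1$-forms. We claim that $\{\eta\wedge\overline{\eta'}\}\ne0$. This is clear if they are proportional. If not, then $\eta\wedge\eta'\neq0$ by the theorem of Castelnuovo and de Franchis \cite[Ch.\,IV, \S5]{BHPV}. So $\int_X\eta\wedge\eta'\wedge\overline\eta\wedge\overline{\eta'}\neq0$, and the claim follows.

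On the space $\PP^5$ of lines in $H^{1,0}(X)$, the cup product thus embeds $I=\cO(-1)\otimes H^{0,1}(X)$ as a subbundle of the trivial bundle with fibre $H^{1,1}(X)$. Since $\eta\wedge\eta=0$, this subbundle is isotropic for the complex bilinear intersection form. Suppose that $h^{1,1}=16$. Then $G=I^\perp/I$ has rank $4$ and carries a non-degenerate symmetric form. If $h$ is the hyperplane class,
\[
c(G)=c(I)^{-1}c(I^*)^{-1}=(1-h^2)^{-6}=1+6h^2+21h^4 .
\]
Topologically, $G$ is the complexification of a real bundle of rank $4$, which is orientable because $\PP^5$ is simply connected. So $c_4(G)$ is the second Pontryagin class of that bundle, which is the square of its Euler class. The Euler class lies in $\Z h^2$, and $21$ is not a square.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:cdf}]
Examples with $q=3$ and $q=4$ were recalled after \eqref{cdf}. Conversely, if $p_g=2q-3$, then $\chi(\cO_X)=q-2\geqslant1$. By Theorem \ref{t:surf},
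\[
\tfrac{56}{25}(q-2)^2\leqslant K_X^2\leqslant9(q-2),
\]
so $q\leqslant6$. If $q=6$, these inequalities force $K_X^2=36$. Noether's formula gives $c_2=12$, hence $b_2=34$ and $h^{1,1}=34-2\cdot9=16$. This contradicts Lemma \ref{l:six}. Finally, a surface with $q=5$ and with no pencil of genus $\geqslant2$ has $p_g\geqslant8$, by \cite{MPP}.
\end{proof}

\section{The volume of irregular varieties in any dimension}\label{s:high}

We shall bound the Seshadri constant of the canonical divisor by induction on the dimension. As in the work of Hacon--McKernan \cite{HM} and Takayama \cite{Ta} on pluricanonical maps, the induction passes to a log canonical centre. We use Kawamata's subadjunction theorem in the following form.

\begin{theorem}[{\cite{Ka}, \cite[Th.\,1.1]{FH}}]\label{t:sub}
Let $X$ be a normal projective variety and $D\geqslant0$ a $\Q$-divisor such that $K_X+D$ is $\Q$-Cartier. Let $V$ be a log canonical centre of $(X,D)$, the pair being log canonical at the generic point of $V$. Let $\nu:V^\nu\to V$ be the normalization. For every ample $\Q$-divisor $H$ on $X$ there is an $\R$-divisor $G\geqslant0$ such that
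\[
\nu^*(K_X+D+H)\sim_\R K_{V^\nu}+G .
\]
\end{theorem}

The centre is found by differentiating in the direction of the parameter. This method is due to Ein, K\"uchle and Lazarsfeld \cite{EKL}; see also Nakamaye \cite{Na}. We include the proof of the version that we need.

\begin{lemma}\label{l:diff}
Let $M$ be a line bundle on a projective variety $X$. For a smooth point $x$, let $R_i(x)\subset H^0(X,M)$ be the space of sections that vanish to order $\geqslant i$ at $x$. Let $x$ be general, $i\geqslant1$, and let $V\ni x$ be an irreducible subvariety on which $R_i(x)$ vanishes. Then every section in $R_{i+k}(x)$ vanishes to order $\geqslant k$ at each point of $V\cap X_{\rm reg}$.
\end{lemma}

\begin{proof}
Over a dense open set $U\subset X_{\rm reg}$ the spaces $R_l(u)$ form subbundles $R_l$ of the trivial bundle. Only finitely many are non-zero. View a local section of $R_l$ as a section $s(u,z)$ of $M$ on an open subset of $U\times X$. It vanishes to order $l$ on the diagonal, so differentiation in $u$ maps $R_l$ to $R_{l-1}$.

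Let $Z\subset U\times X$ be an irreducible component of the common zero set of $R_i$ that contains $\{x\}\times V$. It contains $(x,x)$. There are finitely many components and $x$ is general, so $Z$ contains the diagonal. Hence the second projection $Z\to X$ is dominant. Near a general point of $Z$ we can therefore split the coordinates as $u=(u',u'')$ so that $Z=\{u'=g(u'',z)\}$.

Extend a given element of $R_{i+k}(x)$ to a section $s$ of $R_{i+k}$ over a Zariski neighbourhood of $x$. Its derivatives in $u$ of order $\leqslant k$ vanish on $Z$. Taylor expansion in $u'-g$ shows that $s$ has multiplicity $\geqslant k$ at a general point of $Z$. By semicontinuity the same holds on $\{x\}\times(V\cap X_{\rm reg})$. Restriction to $\{x\}\times X$ does not lower multiplicities.
\end{proof}

The irregularity of a singular variety, and the property of being of general type, refer to a smooth model. We say that $X$ has property $(I_r)$ if there is a countable union of proper subvarieties such that every irreducible subvariety of positive dimension not contained in it has irregularity $\geqslant r$. This includes $X$ itself. The property is birationally invariant, and it passes to subvarieties of positive dimension through a very general point. For $X$ of general type, $\varepsilon(K_X)$ is computed on the canonical model.

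\begin{proposition}\label{p:sesh}
Let $X$ be a projective variety of general type and dimension $n\geqslant1$ with property $(I_r)$. Then $\varepsilon(K_X)\geqslant r/n-n$.
\end{proposition}

\begin{proof}
We argue by induction on $n$, and we may assume that $X$ is a canonical model. Fix a rational number $\tau>\varepsilon(K_X)$. It suffices to show that $\tau\geqslant r/n-n$. If $S(K_X)\leqslant n\tau$, then \eqref{SK} gives $\tau\geqslant r/n-1$ and we are done. So assume that $S(K_X)>n\tau$.

\smallskip
\emph{Step 1: a subvariety that contains the curves of small degree.}
Through every very general point $y$ there is an irreducible curve $C_y$ with
\begin{equation}\label{Cy}
K_X\cdot C_y<\tau\mult_yC_y .
\end{equation}
Fix a very general point $x$. Since $S(K_X)>n\tau$, the class $\sigma^*K_X-n\tau E$ is big. So there is $N$ such that $M=NK_X$ is Cartier, $k=N\tau$ is an integer, and $R_{nk}(x)\ne0$. By \eqref{Cy}, a section of $M$ that vanishes to order $\geqslant k$ at $y$ vanishes on $C_y$.

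Let $Z_j$ be the base locus of $R_{jk}(x)$. Then $C_x\subset Z_1\subset\dots\subset Z_n\neq X$. This is impossible for $n=1$, which starts the induction. For $n\geqslant2$, choose irreducible components $V_j$ of $Z_j$ with $C_x\subset V_1\subset\dots\subset V_n$. Their dimensions lie between $1$ and $n-1$. Hence $V_j=V_{j+1}$ for some $j$. Call this variety $V$, and let $d=\dim V$.

By Lemma \ref{l:diff}, all sections in $R:=R_{(j+1)k}(x)$ vanish to order $\geqslant k$ along $V$. As $V$ contains $x$, a very general point $y$ of $V$ is very general in $X$. So $C_y$ exists and lies in $Z_{j+1}$. The point $y$ lies on no other component of $Z_{j+1}$. We conclude that
\begin{equation}\label{inV}
C_y\subset V\quad\text{for very general }y\in V .
\end{equation}

\emph{Step 2: the canonical divisor of $V$.}
Let $c$ be the log canonical threshold of the base ideal of $R$ at the generic point of $V$. There $X$ is smooth and the ideal has zero set $V$. Blowing up $V$ shows that $c\leqslant(n-d)/k$. Take $l>c$ general divisors $D_1,\dots,D_l$ of sections in $R$, and put $D=\frac cl\sum D_i$. Then $(X,D)$ is log canonical at the generic point of $V$, and $V$ is a log canonical centre. Moreover
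\[
D\sim_\Q\lambda K_X,\qquad\lambda=cN\leqslant\frac{n-d}\tau .
\]
For a rational $\delta>0$, Theorem \ref{t:sub} gives $G\geqslant0$ with
\begin{equation}\label{adj}
K_{V^\nu}+G\sim_\R(1+\lambda+\delta)\,\nu^*K_X .
\end{equation}

\emph{Step 3: comparison of Seshadri constants.}
Since $V$ passes through a very general point of $X$, it is of general type and has property $(I_r)$. Let $V_c$ be its canonical model. Take a very general $y\in V$. It is a smooth point outside the image of $G$, and $V\dashrightarrow V_c$ is an isomorphism near $y$.

Let $0<e<\varepsilon(K_V)$ be rational. The class $\sigma^*K_{V_c}-eE$ on the blow-up of $y$ is ample. So there is an effective $\Q$-divisor, $\Q$-linearly equivalent to $K_{V_c}$, that has multiplicity $\geqslant e$ at $y$ and does not contain the transform of $C_y$. The corresponding pluricanonical form is regular on every smooth model of $V$. It therefore defines an effective divisor $B\sim_\Q K_{V^\nu}$ with the same two properties.

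By \eqref{adj}, the effective divisor $B+G$ is $\R$-Cartier. It does not contain the transform of $C_y$, which is a curve in $V^\nu$ by \eqref{inV}. Intersecting the two and using \eqref{Cy}, we get
\[
e\mult_yC_y\leqslant(1+\lambda+\delta)\,K_X\cdot C_y<(1+\lambda+\delta)\,\tau\mult_yC_y .
\]
Letting $\delta\to0$ and $e\to\varepsilon(K_V)$ gives $\varepsilon(K_V)\leqslant\tau+n-d$. By induction $\varepsilon(K_V)\geqslant r/d-d$. Hence $\tau\geqslant r/d-n\geqslant r/n-n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:high}]
Let $B\subsetneq A$ be an abelian subvariety. The map $X\to A/B$ is not constant. It is generically finite, since otherwise its Stein factorization would be an irregular fibration. There are countably many such $B$. So a subvariety $V$ of positive dimension through a very general point is contracted to a point by none of these maps. Thus the Albanese variety of a smooth model of $V$ maps onto $A$, and $X$ has property $(I_q)$. By Proposition \ref{p:sesh},
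\[
\vol(X)^{1/n}\geqslant\varepsilon(K_X)\geqslant q/n-n .\qedhere
\]
\end{proof}

\begin{example}\label{e:sym}
Let $C$ be a curve of genus $g>n$ with simple Jacobian. Its symmetric power $X=C^{(n)}$ is of general type and has $q=g$. It has no irregular fibration, because its Albanese variety is simple and its Albanese map is generically finite. The covering $C^n\to X$ of degree $n!$ shows that $\vol(X)\leqslant(2g-2)^n$. So the exponents in Theorems \ref{t:surf} and \ref{t:high} are optimal. On the other hand, the product of $C$ with a fixed variety of general type has volume linear in $g$. So fibrations have to be excluded.
\end{example}

\begin{example}
Let $X$ be a compact quotient of the unit ball of $\mathbb C^n$ by a torsion-free lattice. Then $K_X$ is ample, and $(K_X^n)\geqslant1$ is a fixed multiple of the hyperbolic volume $\operatorname{Vol}(X)$. If $X$ has no irregular fibration, Theorem \ref{t:high} gives
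\[
b_1(X)\leqslant C_n\operatorname{Vol}(X)^{1/n},
\]
with $C_n$ depending only on $n$. This is the exponent that the conjecture of Sarnak and Xue \cite{SX} predicts for congruence lattices. Here the lattice need not be arithmetic.
\end{example}

\end{document}
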